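\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Finiteness of knots with a given lens space surgery]{Finiteness of knots in the $3$-sphere with a given lens space surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Berge conjecture describes the knots in the $3$-sphere which have a lens space surgery.
It implies that each lens space arises from only finitely many knots.
We prove this finiteness statement, and its analogue for prism manifolds.
The proof starts from a count of Scharlemann cycles on a Seifert surface.
\end{abstract}

\maketitle

\section{Introduction}

For a knot $K$ in $S^3$, we write $E(K)$ for its exterior, $g(K)$ for its genus, and $K(r)$ for the result of Dehn surgery along a slope $r$.
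The distance between two slopes is denoted by $\Delta$.
If $H_1(K(r))$ has finite order $p$, then $p$ is the distance between $r$ and the longitude.

Berge \cite{Be} constructed a family of knots with lens space surgeries, and the \textit{Berge conjecture} \cite[Problem 1.78]{K} says that there are no others.
Greene \cite{Gr} showed that Berge's knots account for all the lens spaces and all the knot Floer homologies that occur for integral surgeries.
Much less is known about the knots themselves.
The conjecture holds when $p\ge 4g(K)-1$ by Baker \cite{Ba}, for tunnel number one by Li, Moriah and Pinsky \cite{LMP}, and for genus at most five by Schmalian and Sivek \cite{SS}.

The conjecture implies that a given lens space is obtained from only finitely many knots.
As far as we know, this consequence has remained open.
Floer homology bounds the genus of such a knot, but it is only conjectured that there are finitely many L-space knots in each genus \cite{HW,BM}.
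For general manifolds, finiteness fails.
Osoinach \cite{Os} found a manifold which is obtained from infinitely many knots, and Teragaito \cite{Te2} found a Seifert fibered one.
Our main result is the following.

\begin{theorem}\label{main1}
For each $p\ge 2$, only finitely many knots in $S^3$ have a Dehn surgery yielding a lens space of order $p$.
\end{theorem}

This follows from a more general statement.

\begin{theorem}\label{main2}
Let $N$ be a closed $3$-manifold with finite fundamental group, and let $p=|H_1(N)|$.
Only finitely many knots $K$ in $S^3$ with $2g(K)\le p$ have a Dehn surgery yielding $N$.
\end{theorem}

Such a manifold $N$ is an L-space.
Hence a non-trivial knot $K$ with $K(r)\cong N$ is fibered, and $|r|\ge 2g(K)-1$ \cite{OS,OS2,Ni}.
In particular, $p\ge 2g(K)-1$.

\begin{proof}[Proof of Theorem \ref{main1}]
The genus is bounded in terms of $p$, so only finitely many torus knots occur.
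For any other knot the slope is integral \cite{CGLS}, and
$2g(K)-1\le p-2\sqrt{(4p+1)/5}$ by \cite[Theorem 1.4]{Gr}.
Thus $2g(K)\le p$.
Apply Theorem \ref{main2} to each of the finitely many lens spaces of order $p$.
\end{proof}

\begin{corollary}
For each $g$, only finitely many knots of genus $g$ have a lens space surgery.
\end{corollary}

\begin{proof}
There are finitely many torus knots of genus $g$.
For the other knots the slope is integral, and $p\le 4g+3$ by \cite{R}.
\end{proof}

\begin{corollary}
A closed $3$-manifold with finite fundamental group and first homology of even order is obtained from only finitely many knots in $S^3$.
In particular, this holds for every prism manifold.
\end{corollary}

\begin{proof}
If $p$ is even, then $p\ge 2g(K)-1$ implies $p\ge 2g(K)$.
\end{proof}

We use the pair of labelled graphs which Teragaito \cite{Te} used, following \cite{CGLS,GL}, to compare two toroidal surgeries.
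Here a Seifert surface takes the place of one of the two tori.
In Section \ref{preliminaries}, we show that when $p\ge 2g(K)$, surgery creates no new disks or annuli whose boundaries avoid the Seifert surface.
In Section \ref{reduced}, an infinite sequence of knot exteriors is reduced to one fixed manifold together with product regions whose gluing maps diverge.
Section \ref{filled} shows, by means of the graphs, that surgery cannot make these divergences cancel.
Sections \ref{hyperbolic} and \ref{seifert} then prove that the fundamental groups of the surgered manifolds are infinite or arbitrarily large.
The paper ends with some questions.

\section{Preliminaries}\label{preliminaries}

In this section, $M$ is a knot exterior, $F\subset M$ is a Seifert surface of genus $g$, and $r$ is a slope with $p=\Delta(r,\partial F)>0$.
Let $W\subset M$ be a compact connected $3$-manifold which contains a neighborhood of $F\cup\partial M$.
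Let $X=W\cup V$ be the result of attaching a solid torus $V$ to $\partial M$ along $r$.
Note that $\partial X$ is disjoint from $F$.

Let $\widehat S$ be a connected oriented surface properly embedded in $X$.
Suppose that it meets $V$ in $t>0$ meridian disks $u_0,\dots,u_{t-1}$, numbered in order along $V$, and put $S=\widehat S\cap W$.
We arrange that $S$ is transverse to $F$ and that each $\partial u_i$ meets $\partial F$ in $p$ points.
The arcs of $S\cap F$ are the edges of a graph $G_S$ on $\widehat S$ with vertices $u_i$, and of a graph $G_F$ on $F$ whose only vertex is $\partial F$.
An endpoint lying on $\partial u_i$ has \textit{label} $i$.
Along $\partial F$ we read the labels $0,1,\dots,t-1$, repeated $p$ times.

A \textit{face} of $G_F$ is a component of $F$ cut along the edges; circles of $S\cap F$ are ignored here.
A \textit{corner} is an arc of $\partial F$ between consecutive endpoints.
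It has label $i$ if it runs from label $i$ to label $i+1 \pmod t$.
A \textit{Scharlemann cycle} is the boundary of a disk face all of whose corners have the same label.
We allow length one.

\begin{lemma}[The parity rule]\label{parity}
Every edge of $G_S$ joins two vertices at which the core of $V$ crosses $\widehat S$ with opposite signs.
In particular, the two labels of an edge are distinct.
\end{lemma}

\begin{proof}
The two ends of an arc of $S\cap F$ have opposite signs as points of $\partial S\cap\partial F$.
The sign of a point of $\partial u_i\cap\partial F$ depends only on the orientation of $u_i$.
\end{proof}

Scharlemann cycles on a Seifert surface were used by Matignon and Sayari \cite{MSa} to bound reducing slopes.
The count of ascents below is modeled on arguments for commutator length in free products \cite{DH,Ch}.

\begin{lemma}\label{count}
$G_F$ contains at least $p-2g+1$ Scharlemann cycles.
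\end{lemma}

\begin{proof}
There are $e=pt/2$ edges.
The Euler characteristics of the faces add up to $e+1-2g$, so there are at least $e+1-2g$ disk faces.

Traverse the boundary of each face so that the corners follow the direction of $\partial F$.
A passage along an edge from a corner with label $i$ to a corner with label $j$ is an \textit{ascent} if $i<j$, where labels are taken in $\{0,\dots,t-1\}$.
An edge with labels $x,y$ gives the two passages $x-1\to y$ and $y-1\to x$.
By Lemma \ref{parity}, $x\ne y$.
If $x,y\ne0$, exactly one of the two passages is an ascent.
If $x=0$, they are $t-1\to y$ and $y-1\to 0$, and neither is an ascent.
Exactly $p$ edges have the label $0$, so there are $e-p$ ascents in all.

A disk face which is not bounded by a Scharlemann cycle has an ascent.
Hence there are at most $e-p$ such faces.
\end{proof}

\begin{proposition}\label{transfer}
Assume $p\ge 2g$.
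\begin{itemize}
\item[(1)] A curve in $\partial X$ which bounds a disk in $X$ bounds a disk in $W$.
\item[(2)] Let $A\subset X$ be a properly embedded oriented annulus whose boundary curves bound no disks in $X$.
Then $W$ contains an oriented annulus with the same oriented boundary.
\item[(3)] If a sphere in $X$ separates two components of $\partial X$, then so does a sphere in $W$.
\end{itemize}
\end{proposition}

\begin{proof}
In each case, choose a surface $\widehat S\subset X$ of the required kind for which $(t,|S\cap F|)$ is lexicographically least.
Suppose $t>0$.

No circle of $S\cap F$ bounds a disk in $F$.
Otherwise, take an innermost such disk $D$.
Its boundary also bounds a disk in $\widehat S$; in case (2) this follows from the hypothesis.
Surgery along $D$ produces two surfaces, one of which is of the required kind and contradicts minimality.

By Lemma \ref{count}, there is a face $f$ bounded by a Scharlemann cycle.
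Its interior misses $S$.
Let $i$ be the label of its corners, and let $H$ be the part of $V$ between $u_i$ and $u_{i+1}$.
By Lemma \ref{parity}, tubing $\widehat S$ along $H$ gives an oriented surface.
The curve $\partial f$ always runs over the tube in the same direction, so it is non-separating.
Compression along $f$ therefore gives a connected oriented surface with the same boundary and Euler characteristic as $\widehat S$.
This surface meets $V$ in $t-2$ disks.
In case (3), it still separates the two given components, because we changed $\widehat S$ only across a neighborhood of $H\cup f$.
This contradicts minimality.
\end{proof}

\section{Reduced monodromies}\label{reduced}

From now on, we assume that Theorem \ref{main2} fails.
Thus there are infinitely many distinct knots $K_n$ with $K_n(r_n)\cong N$ and $2g(K_n)\le p$.
We pass to subsequences freely, so we may suppose that they all have the same genus $g\ge1$.
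A non-trivial, non-hyperbolic knot with such a surgery is a torus knot or a cable of one \cite[Theorem 7]{BH}, and there are finitely many of these in each genus.
Hence we may suppose that $K_n$ is hyperbolic.
Then $M_n=E(K_n)$ is the mapping torus of a pseudo-Anosov mapping class $\varphi_n$ of a fixed surface $F$.
Isotopies of $F$ may move $\partial F$.

A \textit{domain} is a compact, connected, $\pi_1$-injective subsurface $Y\subset\mathrm{int}\,F$ which misses some essential arc of $F$ and is neither a disk nor a pair of pants.
No essential curve in $Y$ is homotopic into $\partial F$.
If $Y$ has genus $h$ and $b$ boundary components, its \textit{complexity} is $3h+b$.
For non-annular $Y$, let $\mathcal C(Y)$ be its curve graph, with the usual modification for the one-holed torus and the four-holed sphere.

A \textit{presentation} of the sequence $(\varphi_n)$ consists of domains $Y_1,\dots,Y_m$ and a mapping class $\psi$, all independent of $n$, and mapping classes $f_{i,n}$ supported in $Y_i$, such that $\varphi_n$ is conjugate to
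$$\psi f_{m,n}\cdots f_{1,n}.$$

\begin{lemma}\label{factor}
\begin{itemize}
\item[(1)] Some subsequence of $(\varphi_n)$ has a presentation.
\item[(2)] Let $f_n$ be supported in a non-annular domain $Y$, and suppose that $f_n$ moves a fixed vertex of $\mathcal C(Y)$ a bounded distance.
Then, along a subsequence, $f_n$ is a product of a fixed mapping class and of mapping classes supported in fixed domains of smaller complexity.
\end{itemize}
\end{lemma}

\begin{proof}
(2) The mapping class group of $Y$ has finitely many orbits of vertices and edges in $\mathcal C(Y)$.
So $f_n$ is a product of boundedly many factors, each of which belongs to a fixed finite set or stabilizes one of finitely many curves.
The stabilizer of a curve has a subgroup of finite index whose elements are products of classes supported near the curve and in its complementary components.
A class supported in a pair of pants is a product of twists.
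Pass to a subsequence on which all the finite data are constant.
Then move the constant factors to the left, replacing the domains by their images.

(1) On the maximal cusp of $M_n$, the meridian has length at most $6$ and the longitude has length at most $6(2g-1)$ \cite{A,L}.
So the area of the cusp torus is bounded.
By \cite[Theorem 1.2]{FS}, this area is at least a constant, depending only on $g$, times the stable translation distance of $\varphi_n$ in the arc graph of $F$.
That graph is hyperbolic \cite{MS}, so $\varphi_n$ moves some arc a bounded distance.
After conjugating, we may take this arc to be fixed.
Now argue as in (2), using the arc graph.
\end{proof}

Among all presentations of all subsequences, choose one for which the non-increasing list of complexities of the domains is lexicographically least.
Extend the indices to $\mathbf Z$ by $Y_{j+m}=\psi^{-1}(Y_j)$ and $f_{j+m,n}=\psi^{-1}f_{j,n}\psi$.
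Shifting all the indices changes the product only by conjugation.
We say that $Y_j$ \textit{blocks} $Y_i$ if $Y_i$ cannot be isotoped off $Y_j$, or can be isotoped into $Y_j$.

\begin{lemma}\label{minimal}
For each $i$, the following hold.
\begin{itemize}
\item[(1)] If $Y_i$ is an annulus, the twisting exponent of $f_{i,n}$ tends to infinity in absolute value.
Otherwise, $f_{i,n}$ moves any fixed vertex of $\mathcal C(Y_i)$ a distance tending to infinity.
\item[(2)] There is a least $j>i$ such that $Y_j$ blocks $Y_i$, and some component of $\partial Y_j$ cannot be isotoped off $Y_i$.
The same holds for the greatest such $j<i$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Otherwise, along a subsequence, we could absorb $f_{i,n}$ into $\psi$ or apply Lemma \ref{factor}(2).
Either step gives a smaller presentation.

(2) If there were no such $j$, the domains $\psi^{-s}(Y_i)$, $s\ge0$, would be pairwise disjoint up to isotopy and pairwise non-isotopic.
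This is impossible.
It remains to show that $Y_i$ is not isotopic into $Y_j$.
Suppose that it is.
The domains with indices between $i$ and $j$ can be isotoped off $Y_i$.
If $j=i+sm$, then $Y_j$ is isotopic to $Y_i$, and a conjugate of $\varphi_n^s$ preserves $Y_i$.
But $\varphi_n$ is pseudo-Anosov.
If $j\not\equiv i\pmod m$, commute $f_{i,n}$ past the intervening factors, conjugating it by $\psi$ whenever it completes a period.
Then absorb it into the factor with index $j$.
This removes a domain, contradicting minimality.
The case $j<i$ is symmetric.
\end{proof}

Let $M_\psi$ be the mapping torus of $\psi$, formed from $F\times[1/2,m+1/2]$.
Define the \textit{regions} $R_i=Y_i\times[i-1/4,i+1/4]$, and put
$$W=M_\psi-\bigcup_{i=1}^m\mathrm{int}\,R_i.$$
If $m=0$, let $W=M_\psi$.
Then $M_n$ is recovered by gluing the regions back to $W$, with the top of $R_i$ twisted by $f_{i,n}$.
So $W$ lies in every $M_n$, and it contains a neighborhood of the boundary torus and of the fiber $F=F\times\{1/2\}$.

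If $Y_i$ is not an annulus, the top and bottom of $R_i$ are its \textit{sides} $Y_i^+$ and $Y_i^-$.
If $Y_i$ is an annulus, the slope of $\partial Y_i$ on the torus $\partial R_i$ is its \textit{level slope}.
The level slope on $\partial M_\psi$ is that of $\partial F$.
Let $\partial_0W$ be the union of the sides and of these tori.

\begin{lemma}\label{annuliW}
Consider annuli properly embedded in $W$ with boundary in $\partial_0W$.
\begin{itemize}
\item[(1)] If one end is the level slope on a torus, then the other end lies on the same torus.
\item[(2)] Each side contains a non-peripheral curve $\gamma$ such that, if one end is $\gamma$, then the other end lies on the same side.
\end{itemize}
\end{lemma}

\begin{proof}
Lift the annulus $A$ to the infinite cyclic cover $F\times\mathbf R$ of $M_\psi$, where the regions are $R_j$ for $j\in\mathbf Z$.
Since no essential curve in a domain is homotopic into $\partial F$, the annulus cannot join a region to $\partial F\times\mathbf R$.

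(2) Consider $Y_i^+$, and take $j>i$ as in Lemma \ref{minimal}(2).
Choose a non-peripheral curve $\gamma\subset Y_i$ which crosses $\partial Y_j$ essentially.
If the ends of $A$ were separated by $F\times\{j\}$, then $A$ would meet $(F-Y_j)\times\{j\}$ in a curve homotopic to $\gamma$.
This is impossible.
For the same reason, the ends are not separated by $F\times\{i\}$.
Also, $\gamma$ is not homotopic into $Y_l$ for $i<l\le j$.
Hence $A$ ends on $Y_i^+$.
The case of $Y_i^-$ is symmetric.

(1) Let $\gamma$ be the core of an annulus $Y_i$.
It crosses the boundaries of the nearest blocking domains above and below, and it is not homotopic into any domain with index between these, other than $Y_i$.
The same argument shows that $A$ ends on $\partial R_i$.
\end{proof}

\section{The filled manifold}\label{filled}

We may assume that the slopes $r_n$ on $\partial M_\psi$ are either all equal or pairwise distinct.
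If they are equal, let $X$ be the result of filling $W$ along this slope.
If they are distinct, let $X=W$.
Put $\partial_0X=\partial_0W\cap\partial X$, and call its torus components the \textit{twisting tori}.

We recover $N$ from $X$ by gluing back the non-annular regions and filling the twisting tori.
On each twisting torus, the filling slopes may be taken pairwise distinct, and they have constant distance from the level slope.
So they converge to the level slope in the projective line of slopes.
Note that $\partial X\ne\emptyset$.
Otherwise all the $M_n$ would be homeomorphic, contrary to \cite{GL}.

\begin{lemma}\label{annuliX}
The surface $\partial_0X$ is incompressible in $X$, and no sphere in $X$ separates two components of $\partial X$.
Moreover, Lemma \ref{annuliW} holds with $X$ in place of $W$.
\end{lemma}

\begin{proof}
A sphere in $W$ bounds a ball in $M_n$, and this ball contains no region.
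The sides and $\partial M_n$ are $\pi_1$-injective in $M_n$.
A compressing disk in $W$ for a torus $\partial R_i$ would be bounded by the meridian, because the core has infinite order in $\pi_1M_n$.
It would give a non-separating sphere in $M_n$.
This proves the lemma for $W$.
When $X\ne W$, apply Proposition \ref{transfer}.
\end{proof}

Since $X\subset N$, it contains no non-separating sphere.
So $X$ is the connected sum of an irreducible manifold and a closed manifold.
We discard the closed summand and continue to write $X$.
Lemma \ref{annuliX} remains valid.
Let $N_n$ be the closed manifold obtained from $X$ by the $n$th gluing and filling.
It is a connected summand of $N$, so
\begin{equation}\label{bounded}
|\pi_1N_n|\le|\pi_1N|<\infty.
\end{equation}
We shall contradict this inequality.

Let $\Sigma$ be the characteristic submanifold of the pair $(X,\partial_0X)$ \cite{JS,J}.
Its components are $I$-bundles and Seifert manifolds, and every essential map of an annulus into the pair is homotopic into $\Sigma$.

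\begin{lemma}\label{window}
No component of $\Sigma\cap Y_i^\pm$ is isotopic to the whole side $Y_i^\pm$.
\end{lemma}

\begin{proof}
Suppose that a side $Y$ is such a component.
Since $\chi(Y)<0$, it is a component of the horizontal boundary of an $I$-bundle $J$.
If $J$ is a product, then every curve in $Y$ is joined by an embedded annulus to a different component of $\partial_0X$.
This contradicts Lemma \ref{annuliX}.

So $J$ is twisted, and its horizontal boundary is $Y$.
The vertical boundary of $J$ pairs the components of $\partial Y$ by annuli, which close up $Y$ to an oriented surface.
By Proposition \ref{transfer}(2), we may replace each of these annuli by one in $W\subset M_n$ with the same oriented boundary.
Lift such an annulus to the infinite cyclic cover of $M_n$.
Its two ends are homotopic simple closed curves in $F$, so they are isotopic.
Hence we may take each annulus to be the trace of an isotopy of curves lying in fibers.

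Together with $Y$, these annuli form an oriented $2$-cycle in $M_n$.
The tangent vectors to the curves give a nowhere zero section of the tangent plane field of the fibration over the annuli, and this section is tangent to $\partial Y$.
So the Euler class of the plane field takes the value $\chi(Y)\ne0$ on the cycle.
But $H_2(M_n)=0$.
\end{proof}

Let $\mathcal Z_i^\pm\subset\mathcal C(Y_i^\pm)$ be the set of curves homotopic into $\Sigma\cap Y_i^\pm$.
By Lemma \ref{window}, it has finite diameter or is empty.

\section{The hyperbolic pieces}\label{hyperbolic}

For each non-annular region, push $\partial Y_i\times\{i\}$ slightly out of $R_i$ into $X$.
Remove an open neighborhood of the resulting link from $X$, and call the result $X'$.
The new boundary components are the \textit{collar tori}.
Each is joined to its region by a \textit{collar annulus}.
The link components are homotopically non-trivial in $X$, so $X'$ is irreducible.

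Let $E_n\subset N_n$ be the union of $X'$ and the non-annular regions.
Its boundary consists of the twisting tori and the collar tori.
The surface $Y_i\times\{i\}$ extends along the collar annuli to a properly embedded surface $\widehat Y_i\subset E_n$.
Cutting $E_n$ along all these surfaces gives back $X$.
The two sides $Y_i^\pm$ become the two copies of $\widehat Y_i$, and they are identified by $f_{i,n}$.
Thus we regard $\mathcal Z_i^\pm$ as subsets of $\mathcal C(\widehat Y_i)$.
By Lemma \ref{minimal}(1), the distance in this graph between any fixed curve of $Y_i^+$ and any fixed curve of $Y_i^-$ tends to infinity.

\begin{lemma}\label{incompressible}
$E_n$ is irreducible.
The surfaces $\widehat Y_i$, the tori of $\partial E_n$, and all incompressible tori of $X'$ are incompressible in $E_n$.
\end{lemma}

\begin{proof}
By Lemma \ref{annuliX}, $\widehat Y_i$ is incompressible and $E_n$ is irreducible.
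If $\partial E_n$ were compressible, $E_n$ would be a solid torus.
Then there would be no $\widehat Y_i$, so $E_n=X$, contrary to Lemma \ref{annuliX}.

Let $T$ be an incompressible torus in $X'$ which meets the collar annuli minimally.
If it misses them, it is $\pi_1$-injective in the cut-open manifold $X$, and hence in $E_n$.
Otherwise, the surfaces $\widehat Y_i$ cut it into annuli.
If one of these were parallel into some $\widehat Y_i$, it would be parallel into a collar annulus, because its ends are peripheral curves.
The parallelism would lie in $X'$, contrary to minimality.
So these annuli are all essential, and an outermost arc argument shows that $T$ is incompressible in $E_n$.
\end{proof}

Let $\mathcal T$ be a minimal family of incompressible tori which cuts $X'$ into atoroidal and Seifert manifolds \cite{JS,J}.
It is independent of $n$.
We arrange that it meets the collar annuli minimally.
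The components of $E_n$ cut along $\mathcal T$ are called \textit{pieces}.
By \eqref{bounded}, every torus separates $N_n$, so the pieces are arranged in a tree.
A piece containing no region is independent of $n$, and is Seifert or hyperbolic.
By minimality, the fibrations of adjacent Seifert pieces do not match.

\begin{lemma}\label{collar}
A collar annulus either stays in the piece containing its region, or passes from there into a single Seifert piece, in which it is vertical.
\end{lemma}

\begin{proof}
After its first crossing of $\mathcal T$, the annulus consists of essential annuli in pieces of $X'$, each with both ends on tori.
A piece containing such an annulus is Seifert, and the annulus is vertical in some fibration.
Two consecutive ones would give matching fibrations.
\end{proof}

If a piece contains $R_i$, its intersection with $\widehat Y_i$ is a copy of $Y_i$, which we also denote by $\widehat Y_i$.

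\begin{lemma}\label{malnormal}
\begin{itemize}
\item[(1)] Let $\gamma\in\mathcal C(\widehat Y_i)$ lie outside $\mathcal Z_i^+\cup\mathcal Z_i^-$.
If $x\in\pi_1E_n$ conjugates $\gamma$ into $\pi_1\widehat Y_i$, then $x\in\pi_1\widehat Y_i$.
\item[(2)] For large $n$, a piece $Q_n$ which contains a region is hyperbolic.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Otherwise $\gamma$ fixes two edges of the tree dual to the surfaces $\widehat Y_j$.
Then it fixes the edge of $\widehat Y_i$ and an adjacent edge.
So it is an end of an essential map of an annulus into $(X,\partial_0X)$, and it lies in $\mathcal Z_i^+\cup\mathcal Z_i^-$.

(2) Let $T$ be an incompressible torus in $Q_n$ which meets the surfaces $\widehat Y_i$ minimally.
A non-peripheral curve of $T\cap\widehat Y_i$ would lie in $\mathcal Z_i^+\cap\mathcal Z_i^-$, which is empty for large $n$.
Hence $T$ can be pushed off the regions.
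It then lies in a piece of $X'$ which has a boundary component of genus at least two, and which is therefore atoroidal.
So $T$ is boundary-parallel.
If $Q_n$ were Seifert, the surfaces $\widehat Y_i$ would be horizontal and would cut it into $I$-bundles, contrary to Lemma \ref{window}.
Thurston's hyperbolization theorem now applies.
\end{proof}

In each hyperbolic piece, choose the cusp neighborhoods so that the shortest translation on each cusp torus has length one.
They are embedded and disjoint, and each cusp torus has area at least $\sqrt3/2$.
Slopes are measured on these tori.
Recall that a boundary slope of a $\pi_1$-injective surface with $\chi<0$, all of whose boundary curves are parabolic, has length at most $6|\chi|$ \cite{A,L}.

Cutting $Q_n$ along the surfaces $\widehat Y_i$ gives a pared manifold $(Z,P)$, which is independent of $n$.
The surface $\partial Z-P$ is the union of the sides, and it is incompressible.
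The \textit{window} of $(Z,P)$ consists of the $I$-bundles in its characteristic submanifold, together with the thickened frontier annuli of the other components.
We need two known theorems.
The first is the first assertion of \cite[Theorem 0.1]{Th}; see also \cite{MoS}.

\begin{theorem}[Thurston]\label{thurston}
Let $(Z,P)$ be a pared manifold with $\partial Z-P$ incompressible, and let $C$ be a component of the complement of its window.
The restrictions to $\pi_1C$ of the discrete faithful representations of $\pi_1Z$ in $PSL_2(\mathbf C)$ which are parabolic on $P$ form a bounded set, up to conjugacy.
\end{theorem}

\begin{theorem}[{Minsky \cite[Theorem 3.1]{Mi}; see also \cite{Mi2}}]\label{minsky}
Let $Y$ be a compact orientable surface with $\chi(Y)<0$ which is not a pair of pants.
For each sufficiently large $L$, there is a constant $D$ with the following property.
For every discrete faithful representation of $\pi_1Y$ which is parabolic on $\partial Y$, the curves of translation length at most $L$ form a $D$-quasiconvex subset of $\mathcal C(Y)$.
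\end{theorem}

The next proof adapts the counting of short arcs in \cite{FS}.

\begin{lemma}\label{long}
Let $T$ be a boundary torus of $Q_n$ which meets $\partial\widehat Y_i$, where $R_i\subset Q_n$.
Then the least length of a slope on $T$ other than that of $\partial\widehat Y_i$ tends to infinity.
\end{lemma}

\begin{proof}
The slope of $\partial\widehat Y_i$ has bounded length, so it suffices to show that the area of $T$ tends to infinity.
Suppose that the area is bounded along a subsequence.
Then the diameter of $T$ is bounded too.

By Lemma \ref{window}, neither side $Y_i^\pm$ lies in the window of $(Z,P)$.
So $Y_i^\pm$ contains a fixed non-peripheral curve $\alpha^\pm$ in the closure of the complement of the window.
By Theorem \ref{thurston}, $\alpha^\pm$ has bounded translation length in $Q_n$.
The distance between $\alpha^+$ and $\alpha^-$ in $\mathcal C(\widehat Y_i)$ tends to infinity, and $\mathcal Z_i^\pm$ stays within a bounded distance of $\alpha^\pm$.

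Fix an integer $k$.
For large $n$, Theorem \ref{minsky} gives curves $y_1,\dots,y_k$ which are as far as we like from each other and from $\alpha^\pm$.
Their lengths are bounded independently of $k$ and $n$.
By Lemma \ref{malnormal}(1), $y_j$ has cyclic centralizer, so it is loxodromic.
Realize it by a pleated surface homotopic to $\widehat Y_i$.

On this surface, expand a horocycle about a puncture mapping to $T$ until it first touches itself.
Its length is then at most $2\pi|\chi(Y_i)|$.
The point of tangency divides it into two loops, which cobound a pair of pants with the puncture.
Since $Y_i$ is not a pair of pants, one of these loops, say $\gamma_j$, is non-peripheral.
Both $\gamma_j$ and $y_j$ have bounded length on the surface, so they are a bounded distance apart in $\mathcal C(\widehat Y_i)$.
Thus the curves $\gamma_j$ are distinct and lie outside $\mathcal Z_i^+\cup\mathcal Z_i^-$.
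By Lemma \ref{malnormal}(1), they are loxodromic and pairwise non-conjugate in $\pi_1Q_n$.

The image of the horocycle is a parabolic loop of bounded length.
So it lies in a bounded neighborhood of the cusp bounded by $T$.
The image of $\gamma_j$ is not contained in that cusp, so it passes within a bounded distance of $T$.
Choose a point $x$ at depth one in the cusp.
The injectivity radius at $x$ has a universal positive lower bound.
We have found $k$ distinct elements of $\pi_1(Q_n,x)$ represented by loops of uniformly bounded length.
A comparison of volumes in $\mathbf H^3$ bounds $k$, a contradiction.
\end{proof}

\begin{lemma}\label{twist}
Let $T$ be a boundary torus of a hyperbolic piece $Q_n$ which misses all the $\widehat Y_i$.
Let $s_n$ be distinct slopes on $T$ converging to a slope $\sigma$.
Suppose that no embedded annulus in $Z$ joins $\sigma$ to a side.
Then the length of $s_n$ tends to infinity.
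\end{lemma}

\begin{proof}
This is clear if $Q_n$ contains no region.
Otherwise, let $C$ be the component of the complement of the window which contains $T$.
Suppose that $\pi_1C$ is non-abelian.
By Theorem \ref{thurston}, every subsequence of the representations of $\pi_1C$ has a further subsequence which converges, and the limit is discrete and faithful.
So the shape of $T$ stays in a compact set, and the conclusion follows.

If $\pi_1C$ is abelian, then $C$ is a thickened torus.
An embedded annulus in $C$ joins some slope $\tau$ on $T$ to a curve $\gamma$ in a side.
By hypothesis, $\tau\ne\sigma$, so $\Delta(s_n,\tau)\to\infty$.
Cutting the side along $\gamma$ gives a surface of bounded, negative Euler characteristic with parabolic boundary and with $\tau$ as a boundary slope.
So $\tau$ has bounded length.
The product of the lengths of $s_n$ and $\tau$ is at least $\Delta(s_n,\tau)\sqrt3/2$, and the conclusion follows.
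\end{proof}

\section{The Seifert pieces}\label{seifert}

A \textit{branch} is either the closure of a component of $N_n-T$ with $T\in\mathcal T$, or the solid torus attached to a component $T$ of $\partial E_n$.
We distinguish three types of branches $B_n$ with boundary $T$.
\begin{itemize}
\item[(A)] $B_n$ is irreducible, and $T$ is incompressible in $B_n$.
\item[(B)] $B_n$ is a solid torus, and $T$ meets $\widehat Y_i$ for a region $R_i$ outside $B_n$.
The meridian of $B_n$ is not the slope of $T\cap\widehat Y_i$.
\item[(C)] $B_n$ is a solid torus, and its meridians are distinct and converge to a slope $\sigma$.
Either $T$ is a twisting torus with level slope $\sigma$, or the piece of $B_n$ adjacent to $T$ is Seifert with fiber $\sigma$ and has a twisting torus whose level slope is a fiber.
\end{itemize}
The solid tori attached to collar tori have type (B).
Those attached to twisting tori have type (C).

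\begin{lemma}\label{hypfill}
If a branch of type \textup{(B)} or \textup{(C)} is attached to a hyperbolic piece, then the length of its meridian tends to infinity.
\end{lemma}

\begin{proof}
If the common torus meets some $\widehat Y_i$, then $R_i$ lies in the piece by Lemma \ref{collar}, and Lemma \ref{long} applies.
Otherwise the branch has type (C).
An annulus from $\sigma$ to a side would extend to an annulus in $X$ from the level slope of a twisting torus to a side.
Lemma \ref{annuliX} excludes this, so Lemma \ref{twist} applies.
\end{proof}

Now suppose that branches of type (C) are attached to a Seifert piece $Q$ along tori $T_j$.
Fix a fibration and a section of $Q$, and write the meridians as $b_j/a_j$, where $a_j$ is the distance from the fiber.
Call $T_j$ \textit{special} if its limit slope $\sigma$ is the fiber of $Q$.

\begin{lemma}\label{special}
At most one $T_j$ is special.
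If $T_j$ is special, then it is a twisting torus and $|b_j/a_j|\to\infty$.
If not, then $a_j\to\infty$ and $b_j/a_j$ has a finite limit.
\end{lemma}

\begin{proof}
The fibrations of adjacent Seifert pieces do not match, so a special torus is a twisting torus.
Two special tori would be joined by a vertical annulus, contrary to Lemma \ref{annuliX}.
The remaining claims hold because the meridians are distinct and converge to $\sigma$.
\end{proof}

\begin{lemma}\label{branch}
Along a subsequence, every branch has type \textup{(A)}, \textup{(B)} or \textup{(C)}.
A branch whose piece adjacent to $T$ is hyperbolic has type \textup{(A)}.
\end{lemma}

\begin{proof}
We use induction on the number of pieces in $B_n$.
Let $Q$ be the piece adjacent to $T$.
Let $Q^*$ be the union of $Q$ and those smaller branches attached to it which are solid tori.
If $Q^*$ is irreducible with incompressible boundary, then $B_n$ has type (A), because the remaining branches do.

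If $Q$ is hyperbolic, the filling slopes are longer than $2\pi$ for large $n$ by Lemma \ref{hypfill}.
By the $2\pi$-theorem \cite{BH}, $Q^*$ is negatively curved with cusps, so $B_n$ has type (A).

Let $Q$ be Seifert.
For large $n$, no filling slope is a fiber; for type (B) this follows from Lemma \ref{collar}.
So $Q^*$ is Seifert.
We are done unless $Q^*$ is a solid torus, in which case $B_n=Q^*$.

Suppose that a smaller branch attached to $Q$ has type (B).
By Lemma \ref{collar}, it is attached along a collar torus, and the piece containing the corresponding region is adjacent to $Q$.
That piece is hyperbolic, so by induction it cannot lie in one of the smaller branches, which are solid tori.
Hence it lies across $T$, and the collar annulus meets $T$ in a fiber.
A fiber of a fibered solid torus is not a meridian, so $B_n$ has type (B).

Finally, suppose that all the smaller branches have type (C).
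The base orbifold of $Q$ is neither a disk with at most one cone point nor an annulus without cone points.
On the other hand, the base of $Q^*$ is a disk with at most one cone point.
So some $a_j$ equals one, and $T_j$ is special.
By Lemma \ref{special}, $|\sum_j b_j/a_j|\to\infty$.
Up to sign and an additive constant, this sum is the slope of the meridian of $B_n$ on $T$.
So the meridians may be taken distinct, and they converge to the fiber.
Thus $B_n$ has type (C).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By \eqref{bounded}, $N_n$ contains no $\pi_1$-injective torus.
So each torus of $\mathcal T$ bounds a branch of type (B) or (C).
Choose such a branch for each torus, and direct the corresponding edge of the tree of pieces toward it.
Some piece $Q$ has no incoming edge.
Then $N_n$ is the union of $Q$ and branches of types (B) and (C).

If $Q$ is hyperbolic, Lemma \ref{hypfill} and the $2\pi$-theorem show that $N_n$ is negatively curved for large $n$.
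This contradicts \eqref{bounded}.

So $Q$ is Seifert.
It is not a solid torus by Lemma \ref{incompressible}.
It has no collar torus, since otherwise it would be adjacent to a hyperbolic piece by Lemma \ref{collar}, and one of the branches would have type (A).
Hence all the branches have type (C), and there is at least one.
Also, $Q$ is not a thickened torus.
If it were, it would be all of $E_n$, and an annulus would join the level slope of one twisting torus to the other, contrary to Lemma \ref{annuliX}.
For large $n$, the fibration of $Q$ extends to $N_n$.

Suppose that some torus is special.
By Lemma \ref{special}, the Euler number $e_n$ of $N_n$ tends to infinity in absolute value.
By \eqref{bounded}, the base is a sphere or a projective plane.
In the first case $|H_1(N_n)|\ge|e_n|$, and in the second case the corresponding inequality holds for a double cover.
So $|\pi_1N_n|\to\infty$.

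Suppose that no torus is special.
Then every $a_j$ tends to infinity.
Since $Q$ is neither a solid torus nor a thickened torus, the base orbifold of $N_n$ is not a sphere with fewer than three cone points.
Hence it is a good orbifold, and its fundamental group contains an element of order $a_j$.
Again $|\pi_1N_n|\to\infty$.

Both cases contradict \eqref{bounded}, and Theorem \ref{main2} is proved.
\end{proof}

\section{Questions}

Our argument does not decide the following.
\begin{itemize}
\item[(1)] Can the hypothesis $2g(K)\le p$ be removed from Theorem \ref{main2}?
The only case left is surgery of slope $\pm(2g(K)-1)$ yielding a manifold of tetrahedral or icosahedral type.
There Lemma \ref{count} gives no Scharlemann cycle.
\item[(2)] Is there a computable bound, in terms of $p$, for the crossing number of a knot with a lens space surgery of order $p$?
The proof above gives no bound.
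\item[(3)] Is every L-space obtained by Dehn surgery from only finitely many knots in $S^3$?
\end{itemize}

\end{document}
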